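\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\cA{\mathcal A}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\cG{\mathcal G}
\def\cI{\mathcal I}
\def\cN{\mathcal N}
\def\cT{\mathcal T}
\def\bN{\overline{\mathcal N}}
\def\sS{\mathsf S}
\newcommand{\pt}[1]{\langle #1\rangle}

\begin{document}
\title{Sharp extinction time for the contact process\\ on one-dimensional networks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the time that the fully infected contact process needs to die out on a long segment, on a long cycle and, more generally, on a graph obtained from a fixed one by replacing its edges with long paths. For every infection rate above the critical rate of $\Z$, we determine the mean of this time up to a factor $1+o(1)$. It is a constant, times the square root of the number of spanning trees, times a product of vertex weights that depend only on the degrees. With $N$ vertices, this gives $Ce^{\gamma N}$ for the segment and $\sigma\sqrt{2\pi N}\,e^{\gamma N}$ for the cycle, which sharpens the logarithmic asymptotics obtained by Durrett and Schonmann in 1988. We also show that the last infection times of the vertices fluctuate like a Gaussian free field. The proof turns the coupling and product inequality of Schapira and Valesin into an asymptotic identity.
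\end{abstract}

\section{Introduction}
Let $G$ be a finite connected graph. The \textit{contact process} on $G$ with \textit{infection rate} $\lambda>0$ is the Markov chain $(\xi_t)_{t\ge0}$ on the sets of vertices of $G$ with generator
\[
\mathcal Lf(\xi)=\sum_{x\in\xi}\big(f(\xi\setminus\{x\})-f(\xi)\big)+\lambda\sum_{x\in\xi}\sum_{y\sim x}\big(f(\xi\cup\{y\})-f(\xi)\big).
\]
The vertices of $\xi_t$ are called infected. We identify a graph with its vertex set, start from $\xi_0=G$, and define the \textit{extinction time}
\[
\tau_G=\inf\{t:\xi_t=\varnothing\}.
\]
Let $\lambda_c$ be the critical rate for survival of the process on $\Z$. We refer to \cite{Lig} for background.

For $\lambda>\lambda_c$, the process on a long segment is one of the examples for which the pathwise approach to metastability was introduced \cite{CGOV}. It remains near an apparent equilibrium for an exponentially long time, and then dies suddenly. The two main facts are the following.

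\begin{theorem}\label{thm:known}
Let $\lambda>\lambda_c$.
\begin{itemize}
\item[(i)] \cite{DL,DS} There is $\gamma\in(0,\infty)$ such that $\E[\tau_{\{1,\dots,N\}}]=e^{\gamma N+o(N)}$.
\item[(ii)] \cite{Sch,MMVY,SV} Along any sequence of connected graphs with $|G|\to\infty$, the ratio $\tau_G/\E[\tau_G]$ converges in law to an exponential variable of mean one.
\end{itemize}
\end{theorem}

Part (i) has been extended to boxes of $\Z^d$ \cite{Mou} and to several random graphs \cite{SV2}. By part (ii), the asymptotic law of $\tau_G$ is determined by its mean, but part (i) leaves a factor $e^{o(N)}$ in this mean undetermined. An estimate of a metastable lifetime up to a factor $1+o(1)$ is known as an \textit{Eyring--Kramers law}. For reversible dynamics, such laws are usually derived from potential theory and the explicit invariant measure \cite{BdH}. The contact process is not reversible, and its apparent equilibrium is not explicit. Its Eyring--Kramers law is known on complete graphs \cite{AD} and, since the work of Jo \cite{Jo}, on stars. In both cases, symmetry reduces the process to a chain that essentially counts the infected vertices. To our knowledge, the problem has remained open for the segment and the cycle, for every value of $\lambda>\lambda_c$.

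We solve it for these two graphs, and for all networks made of a bounded number of long paths. Fix a finite connected simple graph $H=(V,E)$ with at least one edge, and a number $\Lambda\ge1$. Let $G_n$ be obtained from $H$ by replacing each edge $e$ with a path of $n_e$ edges, where
\begin{equation}\label{eq:lengths}
n\le n_e\le n^{\Lambda}.
\end{equation}
Loops and multiple edges are covered as well, since they can be subdivided beforehand. We write $\sS(G)$ for the number of spanning trees of $G$.

\begin{theorem}\label{thm:main}
For every $\lambda>\lambda_c$ there are positive numbers $\sigma,w_1,w_2,\dots$, depending only on $\lambda$, with $w_2=e^\gamma$, such that for every $H$ and every sequence $(G_n)$ as above,
\begin{equation}\label{eq:main}
\E[\tau_{G_n}]\sim\sigma\sqrt{2\pi\,\sS(G_n)}\ \prod_{x\in G_n}w_{\deg(x)}\qquad\text{as }n\to\infty.
\end{equation}
In particular, as $N\to\infty$,
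\[
\E[\tau_{\{1,\dots,N\}}]\sim\sigma\sqrt{2\pi}\,w_1^2\,e^{\gamma(N-2)},\qquad
\E[\tau_{\Z/N\Z}]\sim\sigma\sqrt{2\pi N}\,e^{\gamma N}.
\]
\end{theorem}

When all the $n_e$ are of order $n$, each independent cycle of $H$ thus contributes a factor of order $\sqrt n$, whereas leaves and branch points contribute only constants. As is already the case for $\gamma$, we have no closed formula for $\sigma$ or the $w_d$.

By the matrix-tree theorem, $\sS(G)$ is the determinant of a reduced Laplacian. It plays the part of the Hessian in the classical Eyring--Kramers formula, as our second result explains. Let $\zeta_x=\sup\{t:x\in\xi_t\}$ be the last time at which $x$ is infected, and fix $o\in V$.

\begin{theorem}\label{thm:gff}
Assume in addition that $n_e/n\to r_e<\infty$ for each $e\in E$. Then
\[
\Big(\frac{\zeta_v-\zeta_o}{\sigma\sqrt n}\Big)_{v\in V}
\]
converges in law to the Gaussian vector $(h_v)_{v\in V}$ with $h_o=0$ and density proportional to $\exp\{-\sum_{e=\{u,v\}}(h_u-h_v)^2/(2r_e)\}$.
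\end{theorem}

Vertices of degree two may be added to $H$ at will. In the sense of finite-dimensional distributions, the last infection times therefore converge to a Brownian motion on the segment, and to a Brownian bridge on the cycle.

We now describe the proofs. Their starting point is an idea of Schapira and Valesin \cite{SV}. An infection that stays alive for a polynomial time is very likely to agree with the process started from full occupancy. A single surviving piece of the graph then restores all the others, so extinction requires all pieces to die within one short time window. In \cite{SV} this gives a lower bound on $\E[\tau_G]$ by the product of the mean extinction times of the pieces, with a polynomial loss. We cut $G_n$ into long paths and small neighborhoods of the vertices of $H$, and we let these pieces overlap. A gluing lemma shows that their joint death is then essentially sufficient for extinction, as well as necessary. The coupling is used on two scales. On $G_n$, it reduces the mean to the probability of dying in a polynomial window. On the small pieces, it locates their deaths up to a polylogarithmic error.

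It remains to understand how a long path dies. This happens along a curve in space-time, and we show that the curve behaves like a random walk indexed by \textit{space}, with variance $\sigma^2$ per site. The walks must meet at the vertices of $H$, which costs the factor $\sS(G_n)^{-1/2}$. Decomposing a subcritical connection into independent pieces is the method of Ornstein--Zernike theory \cite{CCC,CI}. The existing theorems do not apply here, because our curves are oriented and can move backwards at no cost. We use regeneration points in the spirit of Kuczek \cite{Kuc}, and we control them by studying an exploration conditioned to survive, a point of view also taken in \cite{AEGR,DM}.

Section \ref{s:prelim} introduces the curves and proves the coupling and gluing results. Section \ref{s:proofs} analyses the curves in three levels, and then proves Theorems \ref{thm:main} and \ref{thm:gff}. Three lemmas whose proofs follow standard lines are proved in the appendix.

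\section{Preliminary results and tools}\label{s:prelim}

\subsection{Notation and definitions}
We fix $\lambda>\lambda_c$. The letters $c,C$ denote positive constants that may change from line to line. They depend on $\lambda$, and on $H$ and $\Lambda$ when these are involved. We write $G=G_n$ and always take $n$ large. The vertices of $H$ are the \textit{nodes} of $G$. The path that replaces an edge is a \textit{chain}, and a chain without its two nodes is a \textit{strip}.

We use the graphical construction, with time running over $\R$. Each vertex carries recovery \textit{marks} at rate $1$, and each oriented edge carries \textit{arrows} at rate $\lambda$. Almost surely, no two of these occur at the same time. An \textit{infection path} moves forward in time, avoids marks, and jumps only along arrows. We write $(x,s)\leftrightarrow(y,t)$ if there is one from $(x,s)$ to $(y,t)$. Events asserting the existence of infection paths are positively correlated, by Harris' inequality. Reversing time and all arrows preserves the law of the construction.

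A subgraph $F$ \textit{survives} the interval $I=[a,b]$ if some infection path in $F$ goes from time $a$ to time $b$. Otherwise, $F$ \textit{dies in} $I$. We set
\[
p(t)=\P[\tau_G\le t]=\P[G\text{ dies in }[0,t]].
\]
From \cite[Lemmas 2.3 and 2.4]{SV} we take the bound
\begin{equation}\label{eq:attr}
\P[\tau_F\le t]\le t/\E[\tau_F],
\end{equation}
valid for every finite graph $F$, and the following bounds for the segment $\{0,\dots,m\}$:
\begin{equation}\label{eq:segment}
\P[(0,0)\leftrightarrow(m,t)\text{ for some }t\le Cm]\ge c,\qquad\E[\tau_{\{0,\dots,m\}}]\ge e^{cm}.
\end{equation}

Now draw the construction on $\Z$ in the plane, with time pointing up. The \textit{line} $k$ is $\{k+\frac12\}\times\R$, and we write $\pt{k,t}=(k+\frac12,t)$. A \textit{dual path} is a finite succession of the following moves:
\begin{itemize}
\item up the line $k$, along a closed interval that contains no arrow from $k+1$ to $k$;
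\item down the line $k$, along a closed interval that contains no arrow from $k$ to $k+1$;
\item right, from $\pt{k-1,t}$ to $\pt{k,t}$, if the site $k$ has a mark at time $t$;
\item left, from $\pt{k,t}$ to $\pt{k-1,t}$, at any time at which neither line carries an arrow.
\end{itemize}
These are the continuous-time version of the contours of oriented percolation \cite{Dur}. The rules are invariant under time reversal, and they have the following consequence:
\begin{equation}\label{eq:block}
\text{a dual path can cross an infection path only from its right to its left.}
\end{equation}
We use the van den Berg--Kesten (BK) inequality in the following form. If each of two events asserts the existence of a dual path of a given kind, then the probability that they are realized by disjoint paths is at most the product of their probabilities. This follows from \cite{BK} by discretizing time, as in \cite{BG}.

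A \textit{crossing} of the segment $J=\{x,\dots,y\}$ is a dual path that begins with a right step through a mark of $x$, ends with a right step through a mark of $y$, and stays on the lines $x,\dots,y-1$ in between. It depends only on the graphical construction in $J$. Its \textit{height} is the length of the set of times that it visits.

A \textit{curtain} for $J$ over $[a,b]$ is a function $\rho:[a,b]\setminus\{s\}\to J$ that is an infection path on $[a,s)$ and on $(s,b]$, and satisfies $|\rho(s+)-\rho(s-)|\le1$. The time $s\in(a,b)$ is its \textit{gap}, and we require that no arrow occur at that time. The two infection paths are its \textit{lower half} and its \textit{upper half}.

Finally, for $x\le y$, let $\cI_y(x,s)$ be the set of times $t$ such that a dual path on the lines $x,\dots,y$ goes from $\pt{x,s}$ to $\pt{y,t}$. For $x<y$, let
\[
\cN_y(x,s)=\{t\in\cI_{y-1}(x,s):\text{ the site $y$ has a mark at time }t\}.
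\]
This set depends only on the arrows crossing the lines $x,\dots,y-1$ and on the marks of the sites $x+1,\dots,y$. We define $\bN_y(x,s)$ in the same way, allowing all lines $k\le y-1$. We put
\[
\bN_m=\bN_m(0,0),\qquad Z_m=\P[\cN_m(0,0)\ne\varnothing],\qquad Z_0=1.
\]

\subsection{Some preliminary results about dual paths}
The first two lemmas are proved in the appendix.

\begin{lemma}\label{lem:dual}
Let $J$ be a segment and $I$ a compact interval whose endpoints are not times of marks or arrows.
\begin{itemize}
\item[(i)] $J$ dies in $I$ if and only if it has a crossing during $I$.
\item[(ii)] If $J$ dies in $I$, then it has two disjoint crossings during $I$, or a curtain over $I$.
\item[(iii)] The gap of a curtain over $I$ belongs to every subinterval of $I$ in which $J$ dies, and every crossing during $I$ visits this time.
\end{itemize}
\end{lemma}

\begin{lemma}\label{lem:height}
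Let $D$ be the supremum of $|t|$ over the points $\pt{k,t}$ with $k\ge-1$ that can be reached from $\pt{0,0}$ by an arbitrary dual path. Then $\P[D\ge t]\le Ce^{-ct}$.
\end{lemma}

The set $\bN_m$ consists of marks of the site $m$ in $[-D,D]$, so its size has an exponential tail, uniformly in $m$. For every event $A$ it follows that
\begin{equation}\label{eq:tail}
\E[|\bN_m|^2;A]\le C\,\P[A]\log^2(e/\P[A]).
\end{equation}

\begin{lemma}\label{lem:Z}
The sequence $(Z_m)$ is nonincreasing and satisfies $Z_{m+m'}\ge Z_mZ_{m'}$. There is $\gamma\in(0,\infty)$ such that $Z_m\le e^{-\gamma m}$ and $Z_m=e^{-\gamma m+o(m)}$. Moreover, for $m\ge1$,
\begin{equation}\label{eq:bar}
\P[\bN_m\ne\varnothing]\le CZ_m,\qquad\E[|\bN_m|^2]\le Cm^2e^{-\gamma m}.
\end{equation}
\end{lemma}
\begin{proof}
Monotonicity follows by stopping a path at its first step through a given site. Restarting from the earliest mark of $\cN_m(0,0)$ gives supermultiplicativity. Since $Z_1>0$, Fekete's lemma provides $\gamma<\infty$. If $\cN_m(0,0)\ne\varnothing$ and $D<m$, then $\{1,\dots,m\}$ dies in $[-m,m]$. Hence $\gamma>0$, by Lemma \ref{lem:height}, \eqref{eq:attr} and \eqref{eq:segment}.

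Take a self-avoiding dual path showing that $\bN_m\ne\varnothing$. If it visits the line $-1$, split it at its last right step through a mark of the site $0$. The Mecke formula and the BK inequality give
\[
\P[\bN_m\ne\varnothing]\le Z_m+Z_m\int_\R\P[D\ge|t|]\,dt\le CZ_m.
\]
The last bound follows from \eqref{eq:tail}.
\end{proof}

From now on $\gamma$ denotes this constant. Theorem \ref{thm:main} will show that it is the one in Theorem \ref{thm:known}. For a segment with $j$ sites and a time interval of length $t$, summing over the initial mark and using the BK inequality gives
\begin{equation}\label{eq:cross}
\begin{aligned}
\P[\text{a crossing starts in the interval}]&\le Cte^{-\gamma j},\\
\P[\text{two disjoint crossings start in the interval}]&\le Ct^2e^{-2\gamma j}.
\end{aligned}
\end{equation}

\subsection{Coupling and gluing}
We say that $G$ \textit{couples} in $[a,b]$ if the following holds for every $x\in G$. If the infection started from $(x,a)$ is alive at time $b$, then it has visited all nodes, and at time $b$ it equals the infection started from $G\times\{a\}$. As observed in \cite{SV},
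\begin{equation}\label{eq:overlap}
\begin{gathered}
\text{if $G$ survives two overlapping intervals and couples in their intersection,}\\
\text{then it survives their union.}
\end{gathered}
\end{equation}
The next statement is a version of \cite[Proposition 2.7]{SV}, which is formulated for trees. We give a short proof for our graphs.

\begin{proposition}\label{prop:couple}
For all $t\ge0$, $\P[G\text{ does not couple in }[0,t]]\le C|G|e^{-ct/|G|}$.
\end{proposition}
\begin{proof}
Let $s$ be a large constant times $|G|$, and let $x,y$ lie on the same chain. By \eqref{eq:attr}, \eqref{eq:segment} and Harris' inequality, the following events occur together inside the chain with probability at least $c$:
\begin{itemize}
\item the infection from $(x,0)$ reaches both ends before time $s/2$;
\item the point $(y,s)$ is reached from both ends by paths starting after time $s/2$;
\item the chain survives $[0,s]$.
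\end{itemize}
The path in the third event meets one of the paths in each of the other two. So $(x,0)\leftrightarrow(y,s)$ inside the chain with probability at least $c$.

Fix $x\in G$. By Harris' inequality again, with probability at least $c$ we have $(x,0)\leftrightarrow(v,s)$ for some node $v$, and $(u,js)\leftrightarrow(u',(j+1)s)$ inside each chain, for all $1\le j\le|V|$ and all endpoints $u,u'$ of the chain, equal or not. On this event, the infection from $x$ occupies all nodes at time $|V|s$. During the next period, two of its paths traverse each chain in opposite directions, so every infection path spanning that period meets one of them. At time $(|V|+1)s$, the infection from $x$ therefore equals the infection from $G$.

This attempt can be repeated as long as the infection from $x$ is alive. The Markov property and a union bound over $x$ conclude the proof.
\end{proof}

\begin{proposition}\label{prop:mean}
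Uniformly for $|G|^4\le t\le2|G|^4$,
\[
p(t)=\big(1+O(1/|G|)\big)\,t/\E[\tau_G].
\]
\end{proposition}
\begin{proof}
The upper bound is \eqref{eq:attr}. Write $p=p(t)$. We have $p\le te^{-cn}$ by \eqref{eq:segment}. We also have $p\ge e^{-C|G|}$, since $G$ dies if every vertex has a mark and no edge has an arrow during $[0,1]$.

Put $t'=t-|G|^3$, and consider the intervals $[kt',kt'+t]$ for $0\le k<j$. By Harris' inequality, \eqref{eq:overlap} and Proposition \ref{prop:couple},
\[
\P[\tau_G>jt']\ge(1-p)^j-je^{-c|G|^2}.
\]
Summing over $1\le j\le p^{-2}$ gives $\E[\tau_G]\ge t'(1/p-2)$, which proves the lower bound.
\end{proof}

Let $K$ be an integer with $2\le K<n/3$. The first $K$ vertices and the last $K$ vertices of a strip form its two \textit{legs}. The \textit{spider} of a node consists of this node and the adjacent legs. Different spiders are disjoint. Each of them is a subdivided star, so Proposition \ref{prop:couple} and \eqref{eq:overlap} apply to spiders when $K$ is large.

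\begin{lemma}\label{lem:glue}
If every spider and every strip dies in $I$, and every leg has a curtain over $I$, then $G$ dies in $I$.
\end{lemma}
\begin{proof}
Choose one curtain in each leg. The curtains cut $G$ into cells that vary with time, one around each node and one in the middle of each strip. Each cell, together with the legs of the curtains that bound it, is contained in a fixed spider or strip.

Suppose that an infection path $\pi$ spans $I$. Let $t_1$ be the supremum of the times at which it meets a lower half, or $\min I$ if there is none. Let $t_2$ be the infimum of the later times at which it meets an upper half, or $\max I$ if there is none. The path $\pi$ cannot pass a curtain without meeting it. This is true even at the gap, where the curtain moves by at most one site and $\pi$ does not move. So $\pi$ stays in one cell during $(t_1,t_2)$, and the curtains met at $t_1$ and $t_2$ bound this cell. Following the lower half, then $\pi$, then the upper half, we span $I$ inside a single spider or strip. This is a contradiction.
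\end{proof}

\section{Proofs of main results}\label{s:proofs}

\subsection{Level 1: crossings have many cuts}
Fix $L\ge1$ and a finite nonempty set $\cN_0\subseteq[0,L]$. Put
\[
\cI_y=\bigcup_{s\in\cN_0}\cI_y(0,s),\qquad\cN_y=\bigcup_{s\in\cN_0}\cN_y(0,s),\qquad N_y=|\cN_y|.
\]
A site $y\ge1$ is a \textit{cut} if $N_y=1$, and we then write $\cN_y=\{s_y\}$. The next proposition says that a long dual connection can almost always be restarted from a cut, without using anything to the left of that cut.

\begin{proposition}\label{prop:cuts}
For all integers $k\ge0$ and $l\ge1$ with $k+l\le m/2$,
\[
\P\Big[\cI_m\not\subseteq\bigcup_{\text{cuts }y\in(k,k+l]}\cI_m(y,s_y)\Big]\le CN_0^2L^2(k+1)^2e^{-\gamma m-cl}.
\]
\end{proposition}
\begin{proof}
Let $\cC_y$ be the set of points reached from the $\pt{0,s}$, $s\in\cN_0$, by dual paths on the lines $0,\dots,y-1$. Let $\cG_y$ be generated by $\cC_y$, the arrows meeting its closure, and the marks through which a right step can be taken from it. These $\sigma$-fields increase with $y$. The set $\cC_y$ is bounded by Lemma \ref{lem:height}. It is found by finitely many scans along lines, each stopped at the first blocking arrow. By the strong Markov property, resampling all that has been revealed yields a graphical construction $\omega'$ that is independent of $\cG_y$ and has the original law.

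A dual path on the nonnegative lines can leave $\cC_y$ only through a mark of $\cN_y$. After its last exit, it is also a dual path of $\omega'$. Therefore, for $z>y$,
\begin{equation}\label{eq:sandwich}
\bigcup_{s\in\cN_y}\cN_z(y,s)\subseteq\cN_z\subseteq\bigcup_{s\in\cN_y}\bN_z(y,s)(\omega').
\end{equation}

Let $\Q=\P[\,\cdot\mid N_m>0]$ and $h_y=\P[N_m>0\mid\cG_y]$. By \eqref{eq:sandwich} and \eqref{eq:bar}, on $\{N_y>0\}$,
\begin{equation}\label{eq:h}
Z_{m-y}\le h_y\le CN_yZ_{m-y}.
\end{equation}
On this event set $W_y=N_y^2Z_{m-y}/h_y$, so that $c\le W_y\le N_y^2$. For $y<z\le m$ and $A\in\cG_z$, supermultiplicativity gives
\begin{equation}\label{eq:doob}
\E_\Q[W_z;A\mid\cG_y]=\frac{Z_{m-z}}{h_y}\,\E[N_z^2;A\mid\cG_y]\le\frac{W_y}{N_y^2Z_{z-y}}\,\E[N_z^2;A\mid\cG_y].
\end{equation}

\textit{Step 1: under $\Q$, cuts are frequent.} Take two marks in the right-hand side of \eqref{eq:sandwich}. Either some $s\in\cN_y$ is joined to both, or they are reached by disjoint paths from two different elements of $\cN_y$. By the Mecke formula and the BK inequality,
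\[
\E[N_{y+r}^2\mid\cG_y]\le N_y\E[|\bN_r|^2]+N_y^2\E[|\bN_r|]^2.
\]
Using Lemma \ref{lem:Z}, fix $r$ such that $\E[|\bN_r|]^2\le Z_r/4$. By \eqref{eq:doob}, there are constants $N_*$ and $C_*$ such that, whenever $y+r\le m$,
\[
\E_\Q[W_{y+r}\mid\cG_y]\le
\begin{cases}W_y/2&\text{if }N_y>N_*,\\ C_*&\text{if }N_y\le N_*.\end{cases}
\]

Suppose that $1\le N_y\le N_*$. Given $\cG_y$ and the Lebesgue measure $\nu$ of $\cI_{y+r-1}$, the variable $N_{y+r}$ is Poisson with mean $\nu$. By \eqref{eq:sandwich}, $\P[N_{y+r}>0\mid\cG_y]\ge Z_r$ and $\E[\nu\mid\cG_y]\le C$. For a large constant $a$ we obtain
\[
\P[N_{y+r}=1\mid\cG_y]\ge e^{-a}\E[\nu;\nu\le a\mid\cG_y]\ge e^{-a}(Z_r-C/a)>0.
\]
By \eqref{eq:h} and the monotonicity of $Z$, it follows that $\Q[N_{y+r}=1\mid\cG_y]\ge c_*$ for a constant $c_*>0$.

Put $a_*=2C_*/c_*$. Since $W_y\ge c$, in both cases we have
\[
\E_\Q[W_{y+r}+a_*;\,N_{y+r}\ne1\mid\cG_y]\le(1-c)(W_y+a_*).
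\]
Iterating this inequality gives, for $y+j\le m$,
\begin{equation}\label{eq:step1}
\Q[\text{no cut in }(y,y+j]\mid\cG_y]\le CW_ye^{-cj}.
\end{equation}

\textit{Step 2: a cut that fails does so quickly.} For a cut $y<m$, let $y^\dagger$ be the first $z>y$ with $\cN_z(y,s_y)=\varnothing$. This is a stopping time for $(\cG_z)$. We say that the cut \textit{succeeds} if $y^\dagger>m$. By \eqref{eq:h},
\begin{equation}\label{eq:success}
\Q[y\text{ succeeds}\mid\cG_y]=Z_{m-y}/h_y\ge c.
\end{equation}

Suppose that $y^\dagger=z=y+j$ with $j\ge2$, and that $N_z>0$. By \eqref{eq:sandwich}, a dual path of $\omega'$ goes from $\pt{y,s_y}$ to a mark of $z$. It must visit the line $y-1$, because $\cN_z(y,s_y)$ is empty. For the same reason, after its last visit to that line it avoids all points reached from $\pt{y,s_y}$ on the lines $y,\dots,z-1$. Since $\cN_{z-1}(y,s_y)\ne\varnothing$, the segment $\{y+1,\dots,z-1\}$ has two disjoint crossings, both reached from $\pt{y,s_y}$ in $\omega'$.

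Fix $M$ so large that $\P[D\ge Mj]\le Ce^{-2\gamma j}$ for all $j$. By \eqref{eq:cross}, the event just described has conditional probability at most $Cj^2e^{-2\gamma j}$ given $\cG_y$. From \eqref{eq:tail} and \eqref{eq:doob} we get
\begin{equation}\label{eq:step2}
\E_\Q[W_{y+j};\,y^\dagger=y+j\mid\cG_y]\le Cj^4e^{-2\gamma j}/Z_j\le Ce^{-cj}
\end{equation}
whenever $y+j\le m$. This bound also holds for $j=1$, by \eqref{eq:bar}.

\textit{Step 3: repeated attempts.} Let $y_1$ be the first cut after $k$. If $y_i<m$ does not succeed, let $y_{i+1}$ be the first cut after $y_i^\dagger$. In both cases, use the value $m$ if there is no such cut before $m$. Let $Y$ be the first $y_i$ that succeeds or equals $m$. By \eqref{eq:step1} and \eqref{eq:step2},
\[
\Q[y_i^\dagger\le m,\ y_{i+1}-y_i>j\mid\cG_{y_i}]\le Ce^{-cj}.
\]
Together with \eqref{eq:success}, this shows that for a small constant $\delta>0$,
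\[
\E_\Q[e^{\delta(y_{i+1}-y_i)};\,y_i^\dagger\le m\mid\cG_{y_i}]\le1-c.
\]
Sum over the number of attempts, and use \eqref{eq:step1} for $y_1$. This gives $\E_\Q[e^{\delta(Y-k)}\mid\cG_k]\le CW_k$. Hence, by \eqref{eq:bar},
\[
\P[N_m>0,\ Y>k+l]\le Ce^{-\delta l}\,\E[N_k^2]\,Z_{m-k}\le CN_0^2(k+1)^2e^{-\gamma m-\delta l}.
\]

\textit{Step 4: conclusion.} The event in the proposition implies $N_m>0$. If it occurs and $Y\le k+l$, then $Y$ is a successful cut and there is $t\in\cI_m\setminus\cI_m(Y,s_Y)$. After its last visit to the line $Y-1$, a path to $\pt{m,t}$ avoids all points reached from $\pt{Y,s_Y}$ on the lines $Y,\dots,m$. With $m'=\lfloor m/2\rfloor$, the segment $\{m'+1,\dots,m\}$ thus has two disjoint crossings. Outside an event of probability $CN_0e^{-2\gamma m}$, they start in $[-Mm,L+Mm]$. The existence of such crossings is independent of $\{N_{m'}>0\}$, which has probability at most $N_0Z_{m'}$. By \eqref{eq:cross}, this case has probability at most $CN_0L^2m^2e^{-3\gamma m/2}$, which is within the stated bound.
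\end{proof}

\subsection{Level 2: a random walk and a bound with a polynomial correction}
A cut $y>k$ is \textit{$k$-fresh} if $\cN_y(y',s_{y'})=\varnothing$ for every cut $y'\in(k,y)$. This depends only on the construction in $\{0,\dots,y\}$. Given $m$ and an interval $\cT$, a cut $y<m$ \textit{leads to} $\cT$ if $\cN_m(y,s_y)\cap\cT\ne\varnothing$.

Suppose that $y$ leads to $\cT$. Since $\cN_y=\{s_y\}$, an earlier cut $y'$ leads to $\cT$ if and only if $\cN_y(y',s_{y'})\ne\varnothing$. So $y$ is the first cut after $k$ that leads to $\cT$ exactly when it is $k$-fresh. By independence, for $k\le k'<m$,
\begin{equation}\label{eq:renewal}
\begin{aligned}
\P[\cN_m\cap\cT\ne\varnothing]={}&\sum_{k<y\le k'}\int\P[y\text{ is $k$-fresh},\,s_y\in ds]\ \P[\cN_m(y,s)\cap\cT\ne\varnothing]\\
&+\P[\cN_m\cap\cT\ne\varnothing,\text{ no cut in $(k,k']$ leads to }\cT].
\end{aligned}
\end{equation}
The identity remains true conditionally on the construction in a segment of sites $\le k$ and in a segment of sites $>k'$. Its last term is controlled by Proposition \ref{prop:cuts}, applied with $m-1$ in place of $m$.

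Take $\cN_0=\{0\}$, and define $f$ on $\{1,2,\dots\}\times\R$ by
\[
f(y,s)\,ds=e^{\gamma y}\,\P[y\text{ is a $0$-fresh cut},\,s_y\in ds].
\]

\begin{lemma}\label{lem:f}
The function $f$ is a probability density. It is even in $s$, it satisfies $\int f(1,s)\,ds>0$, and $f(y,s)\le Ce^{-c(y+|s|)}$.
\end{lemma}
\begin{proof}
By the Mecke formula for the marks of $y$, the density exists. Moreover, $e^{-\gamma y}f(y,s)$ is at most the probability that $s$ belongs to $\cI_{y-1}$ but not to $\cI_{y-1}(y',s_{y'})$ for any cut $y'<y$. Proposition \ref{prop:cuts} and Lemma \ref{lem:height} give
\[
f(y,s)\le C\min(e^{-cy},e^{\gamma y-c|s|}),
\]
which implies the stated bound. Evenness follows from time reversal, and $\P[N_1=1]>0$ is clear.

Let $f_y=\int f(y,s)\,ds$ and $z_m=e^{\gamma m}Z_m$. With $\cT=\R$, $k=0$ and $k'=m-1$, identity \eqref{eq:renewal} reads
\[
z_m=\sum_{y<m}f_yz_{m-y}+\varepsilon_m,\qquad0\le\varepsilon_m\le Ce^{-cm},\qquad\varepsilon_1>0.
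\]
If $\sum f_y<1$, then $z_m$ decays exponentially. If $\sum f_y>1$, then the power series with coefficients $z_m$ has radius of convergence less than one. Both conclusions contradict Lemma \ref{lem:Z}.
\end{proof}

Define
\[
\mu=\sum_y\int yf(y,s)\,ds,\qquad\sigma^2=\frac1\mu\sum_y\int s^2f(y,s)\,ds,\qquad U=\sum_{j\ge0}f^{*j}.
\]
Thus $U(m,\cdot)$ is the renewal density of a random walk, and $U(0,\cdot)$ is a Dirac mass. Note that $\int U(m,s)\,ds\le1$. Let $\varphi_m$ be the centered Gaussian density of variance $\sigma^2m$. The following local limit theorem is proved in the appendix.

\begin{lemma}\label{lem:llt}
For all large $m$ and all $s\in\R$,
\[
|U(m,s)-\mu^{-1}\varphi_m(s)|\le C/m,\qquad U(m,s)\le Ce^{-|s|/\sqrt m}.
\]
\end{lemma}

\begin{corollary}\label{cor:lower}
We have $p(|G|^4)\ge n^{-C}e^{-\gamma|G|}$.
\end{corollary}
\begin{proof}
For $k=0$ and $k'=m-1$, the last event in \eqref{eq:renewal} contains the event that $m$ is a $0$-fresh cut with $s_m\in\cT$. Iterating \eqref{eq:renewal} therefore gives
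\[
\P[\cN_m(0,s)\cap\cT\ne\varnothing]\ge e^{-\gamma m}\int_\cT U(m,t-s)\,dt.
\]
By Lemma \ref{lem:llt}, with probability at least $n^{-C}e^{-\gamma|G|}$ every strip has a crossing that starts and ends in $[0,1]$. By Lemma \ref{lem:height}, we may also require these crossings to have height at most $|G|^2$. Independently, with probability at least $c$, each node $v$ has a mark at a time $t_v\in[0,1]$ and its edges carry no arrow during $[0,1]$.

Each chain then has a self-avoiding crossing that joins the chosen marks of its nodes. By \eqref{eq:block}, no infection path in the chain passes from below this crossing to above it. At a node $v$, being below means $t<t_v$ for all the adjacent chains. So $G$ dies in $[-2|G|^2,2|G|^2]$.
\end{proof}

\subsection{Level 3: the two ends of a strip decouple}
Let $K$ be large, $L=K^4$, $m\ge10K$ and $t\in\R$. Let $\omega^-$ be the graphical construction in the first $K$ sites of $\{0,\dots,m\}$. Let $\omega^+$ be the construction in the last $K$ sites, shifted in time by $-t$.

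\begin{proposition}\label{prop:ends}
There are nonnegative functions $\alpha,\beta$, depending on $K$ but not on $m$ or $t$, with expectations at most $CKL$, such that
\begin{multline*}
e^{\gamma m}\,\P\big[\{0,\dots,m\}\text{ has a crossing that starts in $[0,L]$ and ends in }[t,t+L]\ \big|\ \omega^-,\omega^+\big]\\
=\alpha(\omega^-)\,\beta(\omega^+)\,\overline U+R.
\end{multline*}
Here $R\ge0$ satisfies $\E[R]\le Ce^{-cK}$, and $\overline U$ is a random weighted average of values $U(m',s)$ with $m-4K\le m'\le m$ and $|s-t|\le4L$.
\end{proposition}
\begin{proof}
Let $\cN_0$ be the set of marks of the site $0$ in $[0,L]$, and let $\cT=[t,t+L]$. The event in question is $\{\cN_m\cap\cT\ne\varnothing\}$. For $K<y\le2K$, put
\[
a(y,ds)=e^{\gamma y}\,\P[y\text{ is a $K$-fresh cut},\,s_y\in ds\mid\omega^-].
\]
For $j\ge K$, start from the single point $\pt{m-j,t+s}$, use only the lines $\ge m-j$, and define cuts accordingly. Put
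\[
b(j,s)=e^{\gamma j}\,\P\big[\cN_m(m-j,t+s)\cap\cT\ne\varnothing,\text{ no cut in $(m-j,m-K]$ leads to }\cT\ \big|\ \omega^+\big].
\]
As functions of $\omega^-$ and $\omega^+$ respectively, $a$ and $b$ do not depend on $m$ or $t$.

Apply \eqref{eq:renewal} once with $(k,k')=(K,2K)$. Then apply it repeatedly from the last cut found, allowing cuts up to $m-K$. The left-hand side in the proposition becomes
\[
R_0+\sum_{K<y\le2K}\ \sum_{K\le j\le m-y}\iint a(y,ds)\,U(m-j-y,\,t+s'-s)\,b(j,s')\,ds'.
\]
Proposition \ref{prop:cuts}, averaged over $\cN_0$, gives $\E[R_0]\le CL^4K^2e^{-cK}$.

The weights $a$ and $b$ are independent, with $\E[a(y,\R)]\le L$ and $\E[b(j,s')]\le1$ by Lemma \ref{lem:Z}. For $j>2K$, Proposition \ref{prop:cuts} gives $\E[b(j,s')]\le Ce^{-cj}$. For $y,j\le2K$ and $|s'|>2L$, Lemma \ref{lem:height} gives
\[
\E[a(y,\R\setminus[-2L,2L])]+\E[b(j,s')]\le CLe^{2\gamma K-cL}.
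\]
Since $\int U(m',s)\,ds\le1$, the terms with $j>2K$, $|s|>2L$ or $|s'|>2L$ have total expectation at most $Ce^{-cK}$. We add them to $R_0$ to form $R$. The remaining terms have the required form, with
\[
\alpha=\sum_{K<y\le2K}a(y,[-2L,2L]),\qquad\beta=\sum_{K\le j\le2K}\int_{-2L}^{2L}b(j,s')\,ds'.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Orient the edges of $H$ arbitrarily. This identifies the strip of $e$ with $\{0,\dots,m_e\}$, where $m_e=n_e-2$, and gives a direction to its crossings and to those of its legs. Let $K$ be any integer with
\begin{equation}\label{eq:K}
(\log n)^2\le K\le4(\log n)^2,
\end{equation}
and set
\[
\ell=K^3,\qquad L=K^4,\qquad T=|G|^4,\qquad I=[-|G|^3,\,T+|G|^3].
\]
A quantity is \textit{negligible} if it is at most $n^Ce^{-cK}e^{-\gamma|G|}$ in absolute value. By Corollary \ref{cor:lower}, it is then $O(p(T)/n)$.

Let $\vartheta$ be uniform on $[0,L]$ and independent of everything else. Cut time into the \textit{blocks} $B_j=[\vartheta+jL,\vartheta+(j+1)L]$. Consider families $i=(i_v)_{v\in V}$ such that each $B_{i_v}$ meets $[0,T]$. Let $\cA(i)$ be the event that
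\begin{itemize}
\item for each node $v$, the spider of $v$ dies in $B_{i_v}$;
\item for each oriented edge $e=(u,v)$, its strip has a crossing that starts in $B_{i_u}$ and ends in $B_{i_v}$.
\end{itemize}
Let $X$ be the number of families $i$ for which $\cA(i)$ occurs, so that $X\le n^C$. We compute $\E[X]$ in two ways.

\begin{claim}\label{cl:one}
We have $\E[X]=(1+O(1/K))\,T/\E[\tau_G]$.
\end{claim}
\begin{proof}
Let $\cD$ be the event that every strip dies in $I$. We call the following events \textit{bad}:
\begin{itemize}
\item[(a)] some strip has a crossing that starts in $I$ and has height more than $|G|^2$;
\item[(b)] $\cD$ occurs, and some leg has two disjoint crossings during $I$;
\item[(c)] $\cD$ occurs, and some leg has a crossing during $I$ of height more than $K^2$;
\item[(d)] $\cD$ occurs, and some spider does not couple in some interval $[k\ell,(k+1)\ell]\subseteq I$.
\end{itemize}
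Event (a) has probability at most $n^Ce^{-c|G|^2}$, by Lemma \ref{lem:height}. On $\cD$, the two legs and the middle part of each strip all die in $I$, and these pieces are disjoint. By independence and \eqref{eq:cross}, event (b) has probability at most $n^Ce^{-\gamma|G|-\gamma K}$. For (c) and (d) we use only the death of the middle parts, together with Lemma \ref{lem:height} and Proposition \ref{prop:couple}. This gives the bound $n^Ce^{-\gamma|G|+CK-cK^2}$. All four probabilities are negligible.

Suppose that $X\ge1$ and no bad event occurs. Since (a) fails, $\cD$ holds. By Lemma \ref{lem:dual}(ii), every leg has a curtain over $I$, so $G$ dies in $I$ by Lemma \ref{lem:glue}. Moreover, if $\cA(i)$ occurs, then $B_{i_v}$ contains the gap of the curtain of each leg of $v$. This almost surely determines $i$, so $X=1$. Up to a negligible term, we have thus
\[
\E[X]\le p(T+2|G|^3).
\]

Conversely, suppose that $G$ dies in $[0,T]$ and no bad event occurs. Again $\cD$ holds, and each leg has a curtain over $I$. The spider of $v$ dies in $[0,T]$. Since (d) fails, \eqref{eq:overlap} shows that it dies in some interval
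\[
I_v=[k\ell,(k+2)\ell],\qquad0\le k\le T/\ell,
\]
and we take the first one. The gaps of the legs of $v$ lie in $I_v\cap[0,T]$.

The strip of $(u,v)$ has a crossing during $[0,T]$. This crossing begins with a crossing of the first leg and ends with a crossing of the last leg. These two visit the corresponding gaps, and have height at most $K^2$. So the crossing of the strip starts within $K^2$ of $I_u$ and ends within $K^2$ of $I_v$. With probability $1-O(\ell/L)$ over $\vartheta$, the $K^2$-neighborhood of each $I_v$ is contained in one block, and then $X\ge1$. Up to a negligible term,
\[
\E[X]\ge(1-C/K)\,p(T).
\]
Proposition \ref{prop:mean} completes the proof.
\end{proof}

Consider a spider with $d^+$ outgoing legs and $d^-$ incoming legs. Write $\omega_J$ for the graphical construction in the leg $J$, and define
\[
\kappa_{d^+,d^-}(K)=\frac1L\,\E\Big[\prod_{J\text{ outgoing}}\alpha(\omega_J)\prod_{J\text{ incoming}}\beta(\omega_J);\text{ the spider dies in }[0,L]\Big].
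\]
Let $\kappa_H(K)$ be the product of these numbers over the nodes of $H$. Put $g=|E|-|V|+1$ and $m_*=\sum_em_e=|G|-|V|-|E|$.

\begin{claim}\label{cl:two}
Up to a negligible term,
\[
\E[X]=\big(1+O(n^{-1/6})\big)\,\frac{T\,\kappa_H(K)\,e^{-\gamma m_*}}{\mu^{|E|}\,(2\pi\sigma^2)^{g/2}\sqrt{\sS(G)}}.
\]
\end{claim}
\begin{proof}
Fix $\vartheta$ and $i$, and condition on the construction in all the spiders. The crossings of the strips are then independent, and Proposition \ref{prop:ends} applies to each of them after a time shift. Expand the product of the resulting expressions. In a term containing a factor $R$, we drop the condition that the spiders die and use the independence of different strips. Since $\overline U\le C$, the contribution of such a term is negligible.

In the remaining term, consider the factor $\overline U$ of an edge $e=(u,v)$. Choose any $t_v\in B_{i_v}$ for each node $v$, and write $\nabla_et=t_v-t_u$. By Lemma \ref{lem:llt} and the smoothness of the Gaussian density,
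\[
|\overline U-\mu^{-1}\varphi_{n_e}(\nabla_et)|\le C\min\big(L/n_e,\,e^{-|\nabla_et|/\sqrt{n_e}}\big)\le Cn^{-1/6}\psi_e(\nabla_et),
\]
where $\psi_e(s)=n_e^{-1/2}e^{-|s|/(4\sqrt{n_e})}$. This bound is deterministic, and $\varphi_{n_e}\le C\psi_e$. The other factors split over the spiders, which are independent. Averaging over the choice of the $t_v$, we obtain, up to a negligible term,
\begin{equation}\label{eq:Ai}
\P[\cA(i)\mid\vartheta]=\frac{\kappa_H(K)\,e^{-\gamma m_*}}{\mu^{|E|}}\int_{\prod_vB_{i_v}}\Big(\prod_e\varphi_{n_e}(\nabla_et)+O(n^{-1/6})\prod_e\psi_e(\nabla_et)\Big)\,dt.
\end{equation}

Let $\Gamma$ range over the spanning trees of $H$. A spanning tree of $G$ is obtained by choosing $\Gamma$ and deleting one edge from each chain outside $\Gamma$. Hence $\sS(G)=\sum_\Gamma\prod_{e\notin\Gamma}n_e$. By the matrix-tree theorem, the reduced Laplacian of $H$ with conductances $1/n_e$ has determinant $\sum_\Gamma\prod_{e\in\Gamma}n_e^{-1}$. With $t_o$ fixed, it follows that
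\[
\int\prod_e\varphi_{n_e}(\nabla_et)\prod_{v\ne o}dt_v=(2\pi\sigma^2)^{-g/2}\,\sS(G)^{-1/2}.
\]
For the error term, bound $\psi_e$ by $n_e^{-1/2}$ outside a spanning tree and integrate along the tree. This gives
\[
\int\prod_e\psi_e(\nabla_et)\prod_{v\ne o}dt_v\le C\min_\Gamma\prod_{e\notin\Gamma}n_e^{-1/2}\le C\,\sS(G)^{-1/2}.
\]
Summing \eqref{eq:Ai} over $i$ gives an integral over a cube of side $T+O(L)$. Under the Gaussian weight, $\max_vt_v-\min_vt_v$ has mean $O(\sqrt{|G|})$. The integration over $t_o$ therefore contributes a factor $T+O(L+\sqrt{|G|})$, and the claim follows.
\end{proof}

The two claims show that, for every orientation and every $K$ satisfying \eqref{eq:K},
\begin{equation}\label{eq:almost}
\kappa_H(K)=\big(1+O(1/K)\big)\,\frac{\mu^{|E|}\,(2\pi\sigma^2)^{g/2}\sqrt{\sS(G)}\ e^{\gamma m_*}}{\E[\tau_G]}.
\end{equation}
The left-hand side does not depend on $n$, and the fraction depends neither on $K$ nor on the orientation. Given a large $K$, take all $n_e$ equal to $n=\lfloor e^{\sqrt K}\rfloor$. Every $K'\in[K,2K]$ then satisfies \eqref{eq:K}, so that
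\[
\kappa_H(K')/\kappa_H(K)=1+O(1/K).
\]
These errors are summable along powers of two. Hence $\kappa_H(K)$ has a limit in $(0,\infty)$, and this limit does not depend on the orientation.

Let $A_d$ be the limit for the star with $d$ edges, so that
\[
\kappa_{d^+,d^-}(K)\,\kappa_{0,1}(K)^{d^+}\,\kappa_{1,0}(K)^{d^-}\longrightarrow A_{d^++d^-}.
\]
For a general $H$, the outdegrees and the indegrees both sum to $|E|$. Multiplying over the nodes, we find that $\kappa_H(K)\to A_1^{-|E|}\prod_vA_{\deg(v)}$. Define
\[
w_d=\frac{\big(\mu A_1e^{-\gamma}\sigma\sqrt{2\pi}\big)^{d/2}}{A_d\,\sigma\sqrt{2\pi}}.
\]
Then \eqref{eq:almost} becomes
\[
\E[\tau_G]\sim\sigma\sqrt{2\pi\,\sS(G)}\ e^{\gamma(|G|-|V|)}\prod_{v\in V}w_{\deg(v)}.
\]
Finally, a path with $2n$ edges is a subdivision both of a single edge and of a path with two edges. Comparing the two formulas gives $w_2=e^\gamma$, and \eqref{eq:main} follows.\qed

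\subsection{Proof of Theorem \ref{thm:gff}}
We first work conditionally on $\{\tau_G\le T\}$. Let $\cA^*$ be the event that $G$ dies in $[0,T]$, no bad event occurs, and the $K^2$-neighborhood of each $I_v$ lies in one block. By the proof of Claim \ref{cl:one}, $\P[\cA^*]\sim p(T)\sim\E[X]$, and on $\cA^*$ exactly one event $\cA(i)$ occurs.

Let $(t_v)$ have density proportional to $\prod_e\varphi_{n_e}(\nabla_et)$ on the cube of Claim \ref{cl:two}. By \eqref{eq:Ai}, the law of the blocks $(B_{i_v})$ given $\cA^*$ is within $o(1)$, in total variation, of the law of the blocks containing $(t_v)$. The vector $((t_v-t_o)/(\sigma\sqrt n))_v$ converges in law to $(h_v)$, and $t_o/T$ is asymptotically uniform on $[0,1]$. Since $L=o(\sqrt n)$, the conditional version of the theorem follows if we show that, on $\cA^*$,
\begin{equation}\label{eq:zeta}
\min I_v-\ell\le\zeta_v\le\max I_v.
\end{equation}

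The first inequality is trivial if $\min I_v=0$. Otherwise, the lower half of the curtain of a leg of $v$ is an infection path spanning $[0,\min I_v]$. Since the spider couples in $[\min I_v-\ell,\min I_v]$, the node $v$ is infected during that interval.

For the second inequality, suppose that an infection path goes from time $0$ to $(v,t)$ with $t>\max I_v$. Since $G$ dies in $[0,T]$, we have $t<T$ and the path meets no upper half. Traced backwards from $(v,t)$, it stays in the cell of $v$ until it reaches time $0$ or meets a lower half, which we then follow. The spider thus survives $I_v$, a contradiction. This proves \eqref{eq:zeta}.

To remove the conditioning, let $k_*$ be the first $k\ge0$ such that $G$ dies in $[kT,(k+1)T]$. Let $\xi'$ be the process started from full occupancy at time $k_*T$. Up to a time shift, it has the conditional law just studied. In particular, with probability tending to one, its last infection times at the nodes all exceed $k_*T+|G|^3$.

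By \eqref{eq:overlap}, the processes $\xi$ and $\xi'$ agree from time $k_*T+|G|^3$ on, provided that the following three conditions hold:
\begin{itemize}
\item $k_*\ge1$;
\item $G$ survives $[kT,(k+1)T+|G|^3]$ for all $k<k_*$;
\item $G$ couples in $[kT,kT+|G|^3]$ for all $k\le k_*$.
\end{itemize}
The event $\{k_*\ge k\}$ depends only on times before $kT$, and $\sum_k\P[k_*\ge k]=1/p(T)$. So one of the conditions fails with probability at most
\[
p(T)+\frac{p(T+|G|^3)-p(T)+e^{-c|G|^2}}{p(T)}.
\]
This tends to zero by Proposition \ref{prop:mean} and Corollary \ref{cor:lower}.\qed

\section{Appendix: Proofs of the auxiliary lemmas}

\subsection{Proof of Lemma \ref{lem:dual}}
A crossing during $I$ would have to pass from the left to the right of any infection path spanning $I$ in $J$. By \eqref{eq:block}, the existence of a crossing therefore implies that $J$ dies in $I$.

Conversely, suppose that $J$ dies in $I=[a,b]$. Let $S$ be the set of points reached from $J\times\{a\}$ by infection paths in $J$, and thicken each $(x,t)\in S$ to $[x-\frac12,x+\frac12]\times\{t\}$. The resulting region contains the bottom of the space-time rectangle and avoids its top. Since the Poisson times are distinct, its boundary inside the rectangle consists of disjoint simple curves. One of them goes from the left side to the right side, with $S$ on its right. Its right steps are at marks, where an infected period ends. Its left steps are at times of arrows, where an infected period begins. No arrow leaves $S$, so its vertical pieces contain no blocking arrow, except at an upper end where a left step occurs. Moving each left step slightly back in time produces a crossing. This proves (i).

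By time reversal, the set $\widehat S$ of points joined to $J\times\{b\}$ provides a second such curve. If the two curves are disjoint, they give two disjoint crossings. Suppose that they intersect. The sets $S$ and $\widehat S$ are disjoint, no arrow goes from $S$ to $\widehat S$, and the Poisson times are distinct. So the curves share either a mark or a vertical piece of positive length. In the first case, an infection path from time $a$ arrives just below the mark, and another one goes from just above it to time $b$. In the second case, there is a time without arrows at which a site of $S$ is adjacent to a site of $\widehat S$. Both cases give a curtain, which proves (ii).

A curtain is an infection path on every subinterval that avoids its gap. Together with (i), this gives (iii).\qed

\subsection{Proof of Lemma \ref{lem:height}}
We use two facts about the supercritical contact process on $\Z$.
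\begin{itemize}
\item Its upper invariant measure dominates a Bernoulli product measure of some density $q>0$ \cite{LS}.
\item There is $c_0>0$ with the following property for all large $z$. Conditionally on survival from $(0,0)$, with probability at least $1-e^{-c_0z}$ there is an infection path $\pi$ from $(0,0)$ with $\pi(u)\le z-c_0u$ for all $u\ge0$. This is \cite[Lemma 4.1(i)]{SV}, after reflecting space.
\end{itemize}
Consider the set of $x$ such that $(x,0)$ is reached from time $-\infty$, and the set of $x$ such that $(x,0)$ is joined to time $+\infty$. These sets are independent, and both are distributed according to the upper invariant measure. Outside an event of probability at most $(1-q^2)^z+ze^{-c_0z}$, there is therefore an infection path $\pi:\R\to\Z$ with
\[
1\le\pi(0)\le z,\qquad\pi(u)\le2z-c_0u\quad\text{for all }u\ge0.
\]
Take $t$ large and $z=\lfloor c_0t/4\rfloor$. Then $\pt{0,0}$ is on the left of $\pi$, while all points $\pt{k,u}$ with $k\ge-1$ and $u\ge t$ are on its right. By \eqref{eq:block}, none of them can be reached. Negative times follow by time reversal.\qed

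\subsection{Proof of Lemma \ref{lem:llt}}
Let $\hat f_y(\theta)$ and $\hat U_m(\theta)$ be the Fourier transforms of $f(y,\cdot)$ and $U(m,\cdot)$, and put $\Phi(z,\theta)=\sum_yz^y\hat f_y(\theta)$. By Lemma \ref{lem:f}, $\Phi$ is analytic for $|z|<e^c$ and $|\mathrm{Im}\,\theta|<c$. The number $\hat U_m(\theta)$ is the coefficient of $z^m$ in $1/(1-\Phi(z,\theta))$.

Since $\hat f_1(0)>0$, the only zero of $1-\Phi(\cdot,0)$ in the closed unit disc is the simple zero $z=1$. Hence there are $\eta,\varepsilon>0$ such that, for complex $|\theta|\le\varepsilon$, the function $1-\Phi(\cdot,\theta)$ has exactly one zero $z(\theta)$ in $|z|<1+\eta$ and none on the boundary. The function $z(\theta)$ is analytic and even, and $\log z(\theta)=\sigma^2\theta^2/2+O(|\theta|^4)$. The residue theorem gives
\begin{equation}\label{eq:residue}
\hat U_m(\theta)=\big(\mu^{-1}+O(|\theta|^2)\big)\,e^{-m(\sigma^2\theta^2/2+O(|\theta|^4))}+O(e^{-cm}),\qquad|\theta|\le\varepsilon.
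\end{equation}

By the Riemann--Lebesgue lemma, the supremum of $|\hat f_1(\theta)|$ over real $|\theta|\ge\varepsilon$ is less than $\hat f_1(0)$. For small $\eta'>0$, the function $\Psi(\theta)=\sum_y(1+\eta')^y|\hat f_y(\theta)|$ is thus at most $1-c$ on this set. It is square integrable, by Plancherel's theorem and Lemma \ref{lem:f}. Cauchy's estimate for $\Phi^2/(1-\Phi)$ gives
\[
|\hat U_m(\theta)-\hat f_m(\theta)|\le C(1+\eta')^{-m}\Psi(\theta)^2\qquad\text{for real }|\theta|\ge\varepsilon.
\]
Since $f(m,\cdot)\le Ce^{-cm}$, Fourier inversion for $U(m,\cdot)-f(m,\cdot)$ proves the first bound, provided that $\varepsilon$ was chosen small enough.

Taking $\theta=\pm i/\sqrt m$ in \eqref{eq:residue} shows that $\int U(m',s)e^{|s|/\sqrt m}\,ds\le C$ for all $m'\le m$. For large $m$ we also have $f(y,s)e^{|s|/\sqrt m}\le Ce^{-cy}$. The second bound now follows from $U(m,\cdot)=\sum_{y\le m}f(y,\cdot)*U(m-y,\cdot)$.\qed

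\end{document}
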